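# The query complexity of asymptotically good relaxed locally decodable codes is Θ(log n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit binary linear relaxed locally correctable codes with rate arbitrarily close to 1, constant correction radius and $O(\log n)$ queries. We also prove that every binary relaxed locally decodable code of constant rate and radius needs $\Omega(\log n)$ queries, even if the code is nonlinear and the decoder is adaptive with two-sided error. The previous bounds were $(\log n)^{2+o(1)}$ and $\Omega(\log n/\log\log n)$. The construction combines the fuzzy block decoding of Blocki and Zhang with a code on the complete flags of a finite vector space, in which one set of parity checks serves logarithmically many scales.

## 1. Introduction

A map $C:\{0,1\}^k\to\{0,1\}^n$ is a *relaxed locally decodable code* (RLDC) with radius $\delta$ and $Q$ queries if there is a randomized algorithm $\mathsf{Dec}$, making at most $Q$ queries, such that for all $x$ and $i$:

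* **Completeness.** $\Pr[\mathsf{Dec}^{C(x)}(i)=x_i]\ge 2/3$.
* **Soundness.** $\Pr[\mathsf{Dec}^{w}(i)\in\{x_i,\bot\}]\ge 2/3$ for every $w$ within Hamming distance $\delta n$ of $C(x)$.

Completeness is *perfect* if the first probability is 1. A *relaxed locally correctable code* (RLCC) has the same guarantees for codeword bits in place of message bits. A linear RLCC is an RLDC under a systematic encoding. These notions are due to Ben-Sasson, Goldreich, Harsha, Sudan and Vadhan [BGHSV] and to Gur, Ramnarayan and Rothblum [GRR].

### Previous results

For constant rate and constant radius, the history is as follows.

| Bound | Queries | Source |
|---|---|---|
| Upper | $(\log n)^{O(\log\log n)}$ | Gur, Ramnarayan, Rothblum [GRR] |
| Upper | $(\log n)^{O(\log\log\log n)}$ | Cohen, Yankovitz [CY22] |
| Upper | $O(\log^{69}n)$ | Kumar, Mon [KM] |
| Upper | $(\log n)^{2+o(1)}$ | Cohen, Yankovitz [CY24] |
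| Lower | $\tilde\Omega(\sqrt{\log n})$ | Gur, Lachish [GL]; Dall'Agnol, Gur, Lachish [DGL] |
| Lower | $\Omega(\log n/\log\log n)$ | Goldberg, Gur, Saraogi [GGS1, GGS2] |

The last bound was proved for linear codes in [GGS1], and for all RLDCs in November 2026 [GGS2]. Cohen and Yankovitz ask for the optimal exponent of $\log n$, and [GGS1] highlights closing the quadratic gap as an open problem. Blocki and Zhang [BZ] obtain constant *amortized* locality on intervals of length $(\log n)^{2+o(1)}$, but do not reduce the cost of decoding one bit.

### New results

We improve both bounds, and they now match.

**Theorem 1.** For every $0<\varepsilon\le 1/2$ and every sufficiently large $n$, there is a binary linear RLCC of length $n$, rate at least $1-\varepsilon$ and radius $\varepsilon^{O(1)}$ that uses $\varepsilon^{-O(1)}\log n$ queries. The corrector is nonadaptive and has perfect completeness. A parity-check matrix can be computed in time $\mathrm{poly}(n)$.

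Moreover, any $\ell$ consecutive codeword bits can be corrected together, with the same guarantees, using $(1+o(1))\ell+\varepsilon^{-O(1)}\log n$ queries.

**Theorem 2.** There is an absolute constant $c_0>0$ such that every RLDC $C:\{0,1\}^k\to\{0,1\}^n$ with radius $\delta$ and $Q$ queries satisfies
$$Q\ \ge\ c_0\,\frac{\log(\delta n)}{\log(2n/k)} .$$

By the Sauer–Shelah lemma, a code of constant rate shatters $\Omega(n)$ coordinates. So even a nonlinear RLCC of constant rate contains an RLDC of constant rate, with the same radius and query complexity. Hence **the optimal query complexity of asymptotically good binary RLDCs and RLCCs is $\Theta(\log n)$.**

### Ideas

Kumar and Mon nest testable codes along a tree of blocks. Cohen and Yankovitz observe that it suffices to test words already close to the code. They also avoid a union bound over levels by considering one level at which the error density crosses a threshold. In their construction each of the $\log n$ levels has its own checks. A level can then afford redundancy only about $1/\log n$, so its checks have weight about $\log n$. This accounts for the exponent 2.

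Our starting point is the *fuzzy block decoding* of Blocki and Zhang: one certifies only that a block has few errors, and so the block may be large. They use large blocks to amortize queries. We use blocks of polynomial size to make room for a structure that is not a tree.

The coordinates are indexed by complete flags in $\mathbb F_q^N$, with $N\approx\sqrt{\log n}$. With constant redundancy, we make the code testable on the set of flags through *any* one or two given subspaces. Following $O(N^2)$ such overlapping sets, we pass from the whole word to a block of size at most $n^{0.99}$, at constant cost per step. Nesting these codes gives a geometric series with sum $O(\log n)$.

The lower bound follows the sampling method of [KT, GL] and the guess-and-verify scheme of [GGS2]. That scheme guesses which coordinates the decoder queries often, at a cost of $\log n$ bits per coordinate. We learn these coordinates from the sample, with $O(1)$ guessed bits per candidate.

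Logarithms are base 2, and $h_2$ is the binary entropy function. We do not optimize constants.

## 2. Base codes

For a binary word $e$ and a set $A$ of coordinates, let $\|e\|_A$ be the fraction of $A$ on which $e$ is nonzero. We omit $A$ when it is the set of all coordinates. We call the nonzero coordinates *errors*.

A *test* for a linear code picks a random list of parity checks of the code, independently of the input. It reads the coordinates involved and rejects if a check fails. A test never rejects a codeword $c$, and it behaves on $c+e$ exactly as on $e$.

To *shorten* a code is to fix some coordinates to zero and delete them. This does not increase the codimension, and tests carry over.

The next lemma is a standard property of expander codes [SS], called vicinity testability in [CY24].

**Lemma 3.** There is an absolute constant $c_1$ with the following property. Let $0<\rho\le1/2$, $\gamma=\rho^{c_1}$ and $m\ge1/\gamma$. Then there is a linear *base code* of length $m$ and codimension at most $\rho m$, with a test that makes at most $1/\gamma$ queries and rejects every $e$ with $\|e\|\le\gamma$ with probability at least $\|e\|/16$. In particular, its relative distance exceeds $\gamma$.

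*Proof.* Put $\xi=(\rho/32)^2$. For every perfect square $v$ there is an explicit 8-regular multigraph on $v$ vertices whose nontrivial eigenvalues have absolute value at most $5\sqrt2$ [HLW, Section 8]. Take a power and then the bipartite double cover. This gives a $d$-regular bipartite multigraph with $v$ vertices per side and normalized second singular value at most $\xi/4$. Here $16/\rho\le d\le\rho^{-O(1)}$, and $d$ does not depend on $v$.

Choose $c_1$ so that $\gamma\le\min(1/d,\xi^2/4)$. Let $v$ be the least square with $vd\ge m$, so that $vd\le4m$.

Since $h_2(\xi)\le2\sqrt\xi=\rho/16$, the Gilbert–Varshamov bound gives a linear inner code of length $d$, distance greater than $\xi d$ and codimension at most $\rho d/8$. Put bits on the edges, impose the inner code at every vertex, and shorten to length $m$. The codimension is at most $2v\cdot\rho d/8\le\rho m$. The test checks a random vertex.

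Let $\beta\in[\|e\|/4,\|e\|]$ be the error density on all $vd$ edges. On each side, at most a $\beta/\xi$ fraction of the vertices see more than $\xi d$ errors. By the expander mixing lemma, the fraction of edges joining two such vertices is at most
$$(\beta/\xi)^2+(\xi/4)(\beta/\xi)\le\beta/2 .$$
Every other erroneous edge has an endpoint that violates the inner code. So at least $\beta v/2$ of the $2v$ vertices reject. ∎

## 3. Disjoint parts of a random flag are weakly correlated

Let $X$ be the set of complete flags $x=(V_0\subset V_1\subset\dots\subset V_N)$ in $\mathbb F_q^N$, where $\dim V_k=k$. Put $J=\{0,\dots,N\}$, and write $x_I=(V_k)_{k\in I}$ for $I\subseteq J$.

A *chain* $\tau$ is a set of nested subspaces, and $X_\tau$ is the set of flags containing $\tau$. By symmetry, $|X_\tau|$ depends only on the dimensions of the members of $\tau$.

Put $\lambda=2/\sqrt q$. It is essential that the following bound does not depend on $N$. General bounds of this kind appear in [Pey]; we give a direct proof.

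**Lemma 4.** Let $x$ be uniform in $X_\tau$, and let $I,I'\subseteq J$ be disjoint. If $f$ is a real function of $x_I$ and $g$ is a real function of $x_{I'}$, then
$$|\mathrm{Cov}(f,g)|\le\lambda\sqrt{\mathrm{Var} f\cdot\mathrm{Var}\, g}.$$
In particular, events $E$ and $E'$ determined by $x_I$ and $x_{I'}$ respectively satisfy
$$\Pr[E\cap E']\le\Pr[E]\Pr[E']+\lambda\sqrt{\Pr[E]\Pr[E']}.\tag{1}$$

*Proof.* Call $k$ *pinned* if $k\in\{0,N\}$ or $\tau$ has a member of dimension $k$. The sequence $V_0,\dots,V_N$ is a Markov chain. Define
$$f_k=\mathbb E[f\mid V_0,\dots,V_k],\qquad d_k=\mathbb E(f_k-f_{k-1})^2\quad(1\le k\le N),$$
and put $d_{N+1}=0$. Then $\sum_k d_k=\mathrm{Var} f$. We claim that
$$d_k\le d_{k+1}/q\qquad\text{for }k\notin I,\ 1\le k\le N.\tag{2}$$

If $k$ is pinned, then $d_k=0$. Suppose it is not. Since $f$ does not involve $V_k$, the Markov property shows that $f_{k+1}$ is a function of $V_0,\dots,V_{k-1}$ and $V_{k+1}$. If $k+1$ is pinned, this again gives $d_k=0$.

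Otherwise, let $W$ be the subspace at the first pinned index above $k$, and condition on $V_0,\dots,V_{k-1}$. Then $(V_k,V_{k+1})$ is a uniform incident point–line pair in the projective space of $W/V_{k-1}$.

The walk from a point to a line to a point stays in place with probability $1/(q+1)$. Otherwise it moves to a uniformly random different point. So its nontrivial eigenvalues are at most $1/(q+1)$. Therefore, taking the conditional expectation of a function of the line, given the point, multiplies its variance by at most $1/(q+1)$. Apply this to $f_{k+1}$ and average over the conditioning. We get $d_k\le(d_k+d_{k+1})/(q+1)$, which is (2).

Thus $\sum_{k\notin I}d_k\le\mathrm{Var} f/q$, and the analogous bound holds for $g$ and $I'$. Now
$$\mathrm{Cov}(f,g)=\sum_k\mathbb E\,(f_k-f_{k-1})(g_k-g_{k-1}).$$
Split the sum into the terms with $k\notin I$ and those with $k\in I$. The latter have $k\notin I'$. By Cauchy–Schwarz, each part has absolute value at most $\sqrt{\mathrm{Var} f\cdot\mathrm{Var}\, g/q}$. ∎

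## 4. The flag code

Fix $0<\rho\le 1/2$, and let $\gamma$ be as in Lemma 3. Define the following parameters:

* $D$ is the least integer with $(15/16)^D\le\gamma/4$.
* $\theta=\gamma^4/64$ and $\kappa=\gamma/(96D(D+1))$.
* $q$ is the least power of 2 with $q\ge2^D$ and $\lambda=2/\sqrt q\le\theta/4$.

Then $D=O(\log(1/\rho))$, and $q$, $1/\theta$ and $1/\kappa$ are all $\rho^{-O(1)}$. None of them depends on $N$.

Let $T$ be the set of all $D$-tuples $t=(I_1,\dots,I_D)$ of subsets of $J$. For an integer $R\ge1/\gamma$, the set of coordinates is
$$\Omega=X\times T\times[R].$$
We use $D+1$ partitions of $\Omega$. The parts containing $(x,t,r)$ are:

* its *row*, $\{x\}\times T\times[R]$;
* for each $a\in[D]$, its *$a$-cell*, $\{x'\in X:x'_{I_a}=x_{I_a}\}\times\{t\}\times[R]$.

Every part has size at least $1/\gamma$. The **flag code** consists of the words whose restriction to each part lies in the base code of that length. Its codimension is at most $(D+1)\rho|\Omega|$.

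Fix a word $e\in\mathbb F_2^\Omega$. For a chain $\tau$, put
$$\Omega_\tau=X_\tau\times T\times[R],\qquad\beta(\tau)=\|e\|_{\Omega_\tau}.$$
Call $\tau$ *clean* if $\beta(\tau)\le\theta$, and *dirty* otherwise.

The test $\mathcal T_\tau$ picks a uniform point of $\Omega_\tau$ and a uniform one of the $D+1$ partitions. It runs the base test on the part containing that point, so it makes at most $1/\gamma$ queries. Let $\mathrm{rej}(\tau)$ be the probability that it rejects $e$.

**Lemma 5.** If $\tau$ is clean and has at most two members, then $\mathrm{rej}(\tau)\ge\kappa\,\beta(\tau)$.

*Proof.* Write $\beta=\beta(\tau)$. Measures refer to the uniform distributions on $\Omega_\tau$ and $X_\tau$.

Call a part *useful* if it lies inside $\Omega_\tau$ and has error density at most $\gamma$. Let $u$ be the measure of the errors that lie in at least one useful part. By Lemma 3,
$$\mathrm{rej}(\tau)\ge \frac{u}{16(D+1)}.\tag{3}$$

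Let $G\subseteq X_\tau$ be the set of flags whose rows have error density greater than $\gamma$. Then $\Pr[G]\le\beta/\gamma$. The errors in $\Omega_\tau$ whose flag is outside $G$ lie in useful rows, so they have measure at most $u$.

Let $P$ be the set of dimensions in $\tau$. For $P\subseteq I\subseteq J$, define
$$E_I=\{x\in X_\tau:\ \Pr[G\mid x_I]>\gamma/2\}.$$
Markov's inequality gives $\Pr[E_I]\le2\beta/\gamma^2$. Put $I'=P\cup(J\setminus I)$. Since $x_P$ is constant on $X_\tau$, inequality (1) applies and gives
$$\Pr[E_I\cap E_{I'}]\le\frac{2\beta}{\gamma^2}\Big(\frac{2\beta}{\gamma^2}+\lambda\Big)\le\frac\beta8 .$$
Here we used that both terms in the parentheses are at most $\gamma^2/32$.

Let $I$ be a uniform superset of $P$. Then $I'$ is also a uniform superset of $P$. Call $x$ *exceptional* if $\Pr_I[x\in E_I]>3/4$. Such an $x$ lies in $E_I\cap E_{I'}$ with probability greater than $1/2$. So the exceptional flags have measure at most $\beta/4$.

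Now consider an error $(x,t,r)\in\Omega_\tau$ that lies in no useful part. Then $x\in G$, and one of three cases holds.

1. *The flag $x$ is exceptional.* These errors have measure at most $\beta/4$.

2. *The flag $x$ is not exceptional, and no $a$ satisfies both $I_a\supseteq P$ and $x\notin E_{I_a}$.* For fixed non-exceptional $x$ and uniform $t$, each $a$ independently satisfies both conditions with probability at least $\frac14\cdot\frac14$. So these errors have measure at most $(\beta/\gamma)(15/16)^D\le\beta/4$.

3. *Some $a$ satisfies both conditions.* Then the $a$-cell lies in $\Omega_\tau$. It is not useful, so its error density exceeds $\gamma$. At most a $\gamma/2$ fraction of the cell has its flag in $G$. Hence more than a $\gamma/2$ fraction consists of errors with flag outside $G$. For each $a$, such cells have total measure at most $2u/\gamma$.

Therefore $\beta\le u+\beta/2+2Du/\gamma$, which gives $u\ge\gamma\beta/(6D)$. Substitute this into (3). ∎

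## 5. Certifying a block with O(log n) queries

We show that if a subspace $Z$ is dirty while the whole word has few errors, then $O(N^2)$ of the tests $\mathcal T_\tau$ detect this. The following estimate is used twice.

**Lemma 6.** Let $x$ be uniform in some $X_\tau$. Let $E$ and $E'$ be events determined by $V_k$ and $V_{k'}$ respectively, where $k\ne k'$. Suppose that $\Pr[E]\ge\theta/4>\Pr[E']$. If a random variable $g\in[0,1]$ satisfies $\mathbb E[g\mid E]\ge\theta$, then $\mathbb E[g\mathbf 1_{\neg E'}]\ge\theta^2/8$.

*Proof.* By (1),
$$\mathbb E[g\mathbf 1_{\neg E'}]\ge\theta\Pr[E]-\Pr[E\cap E']\ge\Pr[E]\,(\theta-\theta/4-\lambda)\ge\theta^2/8.\qquad∎$$

For subspaces $U'\subset U$ of dimensions $a-1$ and $a$, define
$$\sigma(U',U)=\sum_{k=a}^N\ \mathbb E_{x\in X_{U',U}}\ \mathrm{rej}(U',V_k).$$

**Lemma 7.** If $U'$ is clean, then $\displaystyle\sigma(U',U)\ge\frac{\kappa\theta^2}{8(q+1)}\,\beta(U',U)$.

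*Proof.* If $(U',U)$ is clean, the term $k=a$ suffices by Lemma 5. Suppose it is dirty.

Let $x$ be uniform in $X_{U',U}$, and let $E_k$ be the event that $(U',V_k)$ is dirty. Then $\Pr[E_a]=1$. Also $\Pr[E_N]=0$, because $\beta(U',V_N)=\beta(U')$. Choose $k$ with $\Pr[E_k]\ge\theta/4>\Pr[E_{k+1}]$, and put
$$g=\beta(U',V_k,V_{k+1}).$$

Given $V_k$, the space $V_{k+1}$ is uniform among all $(k+1)$-dimensional spaces containing $V_k$. Hence $\mathbb E[g\mid V_k]=\beta(U',V_k)$, and so $\mathbb E[g\mid E_k]\ge\theta$.

Given $V_{k+1}$, the space $V_k$ is uniform among the hyperplanes of $V_{k+1}$ that contain $U$. Put $s=k+1-a\ge1$. Among the hyperplanes that contain $U'$, these form a fraction
$$\frac{q^s-1}{q^{s+1}-1}\ge\frac1{q+1}.$$
The average of $\beta(U',\cdot\,,V_{k+1})$ over all hyperplanes containing $U'$ is $\beta(U',V_{k+1})$. Therefore
$$\mathbb E[g\mid V_{k+1}]\le(q+1)\,\beta(U',V_{k+1}).$$

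Lemmas 6 and 5 now give
$$\frac{\theta^2}8\le(q+1)\,\mathbb E\big[\beta(U',V_{k+1})\mathbf 1_{\neg E_{k+1}}\big]\le\frac{q+1}\kappa\,\mathbb E\,\mathrm{rej}(U',V_{k+1}).$$
Since $\beta(U',U)\le1$, the lemma follows. ∎

Now take $N=2h$ with $h\ge1$. For a subspace $Z$ of dimension $h$, define
$$\sigma(Z)=\mathrm{rej}(Z)+\sum_{a=1}^h\ \mathbb E_{x\in X_Z}\ \sigma(V_{a-1},V_a).$$

**Lemma 8.** If $\|e\|\le\theta$, then $\displaystyle\sigma(Z)\ge\frac{\kappa\theta^4}{64(q+1)}\,\beta(Z)$.

*Proof.* If $Z$ is clean, the first term suffices by Lemma 5. Suppose it is dirty.

Let $x$ be uniform in $X_Z$, and let $E_a$ be the event that $V_a$ is dirty. Then $\Pr[E_h]=1$. Also $\Pr[E_0]=0$, because $\beta(V_0)=\|e\|$. Choose $a\le h$ with $\Pr[E_a]\ge\theta/4>\Pr[E_{a-1}]$, and put $g=\beta(V_{a-1},V_a)$.

Given $V_a$, the space $V_{a-1}$ is a uniform hyperplane of it, so $\mathbb E[g\mid V_a]=\beta(V_a)$. By Lemma 6,
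$$\mathbb E\big[\beta(V_{a-1},V_a)\,\mathbf 1\{V_{a-1}\text{ is clean}\}\big]\ge\theta^2/8 .$$
Apply Lemma 7 to each pair with $V_{a-1}$ clean, and use $\beta(Z)\le 1$. ∎

Expanding the definitions writes $\sigma(Z)$ as the sum of the rejection probabilities of at most $1+hN\le N^2$ tests. Each of them samples a chain $\tau$ from a distribution that does not depend on $e$, and then runs $\mathcal T_\tau$.

The **block test for $Z$** runs all these tests independently. It makes at most $N^2/\gamma$ queries, and it rejects with probability at least
$$1-\exp(-\sigma(Z))\ge\tfrac12\min(1,\sigma(Z)).\tag{4}$$

This gives our fuzzy block decoder, which we state for all lengths.

**Proposition 9.** There is an absolute constant $c\ge c_1$ with the following property. Let $0<\varepsilon\le1/2$, $\zeta=\varepsilon^c$ and $m\ge1/\zeta$. Then there are:

* a linear code of length $m$ and codimension at most $\varepsilon m$;
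* a partition of its coordinates into blocks of size between $m^{1/2}$ and $m^{0.99}$;
* for each block $A$, a test that makes at most $\zeta^{-1}\log m$ queries and rejects every $e$ with $\|e\|\le\zeta$ with probability at least $\zeta\|e\|_A$.

*Proof.* Since $D=O(\log(1/\rho))$, we can choose $\rho=\varepsilon^{O(1)}$ with $2(D+1)\rho\le\varepsilon$. If $c$ is large enough, then $m\ge q^{16}$, $\sqrt m\ge1/\gamma$ and $2m^{63/64}\le m^{0.99}$.

Let $h\ge 1$ be the largest integer with $q^{16h^2}\le m$, and put $N=2h$. Then $m<q^{64h^2}$ and $N^2\le\log m$. We have $|X|\le q^{N^2}$ and $|T|=2^{D(N+1)}\le q^{N^2}$. Hence $F:=|X||T|\le\sqrt m$.

Take $R=\lceil m/F\rceil\ge\sqrt m$, so that $m\le|\Omega|<m+F\le 2m$. Shorten the flag code to length $m$, deleting at most one coordinate from each set $\{x\}\times\{t\}\times[R]$. The codimension is at most $2(D+1)\rho m\le\varepsilon m$.

The blocks are what remains of the sets $\Omega_Z$ with $\dim Z=h$. These sets partition $\Omega$ into at least $q^{h^2}\ge m^{1/64}$ equal parts. So each block has size at most $2m^{63/64}$. Each block also has size at least $|T|(R-1)\ge\sqrt m$.

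Extend $e$ by zeros to $\Omega$. This does not increase its density. The block $A$ contains at least half of its set $\Omega_Z$, so $\beta(Z)\ge\|e\|_A/2$. If $\|e\|\le\theta$, then Lemma 8 and (4) show that the block test rejects with probability at least
$$\frac{\kappa\theta^4}{256(q+1)}\,\|e\|_A .$$
It makes at most $\gamma^{-1}\log m$ queries. Each of $\gamma$, $\theta$, $\kappa$ and $1/q$ is at least $\varepsilon^{O(1)}$, so a large enough absolute $c$ works. ∎

## 6. Proof of Theorem 1

**The code.** Put $\varepsilon_i=\varepsilon/(4i^2)$ and $\zeta_i=\varepsilon_i^{\,c}$. We build a tree of sets of coordinates, with root $[n]$ at depth 1.

* On a node of depth $i$ and size greater than $\log n$, impose the code of Proposition 9 with parameter $\varepsilon_i$. Its blocks are the children of the node.
* A node of size at most $\log n$ is a leaf. On it, impose the base code with $\rho=\varepsilon/2$.

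A node of depth $i$ has size at most $n^{0.99^{i-1}}$, so the depth is $O(\log\log n)$. Every node has size at least $\sqrt{\log n}$, whereas $1/\zeta_i\le(\varepsilon^{-1}\log\log n)^{O(1)}$. So all the required codes exist when $n$ is large.

The inner codes of Lemma 3 have length $(\varepsilon^{-1}\log\log n)^{O(1)}$, and exhaustive search finds them in time $n^{o(1)}$. The rest of the construction takes polynomial time.

Nodes of equal depth are disjoint, and so are the leaves. The total codimension is therefore at most $\sum_i\varepsilon_in+\varepsilon n/2\le\varepsilon n$.

**The corrector.** Given a coordinate $u$ and a word $w$, let $[n]=A_1\supset\dots\supset A_s\ni u$ be the path to the leaf containing $u$.

1. For each $i<s$, run the test for the block $A_{i+1}$ of $A_i$ independently $\lceil2/(\zeta_i\zeta_{i+1})\rceil$ times.
2. Read $w|_{A_s}$ and check that it lies in the leaf's base code.
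3. Output $\bot$ if any check fails. Otherwise output $w_u$.

This is nonadaptive and has perfect completeness. The number of queries is at most
$$\log n+\sum_{i\ge1}O(\zeta_{i+1}^{-3})\,0.99^{\,i-1}\log n=\varepsilon^{-O(1)}\log n .$$

**Soundness.** Let $w$ be a codeword plus $e$, where $\|e\|\le\zeta_1=(\varepsilon/4)^c$. If $e_u=0$, the output is never wrong. Suppose $e_u=1$.

If $\|e\|_{A_s}\le\zeta_s$, then $e|_{A_s}$ is nonzero and has density at most $(\varepsilon/2)^{c_1}$. By Lemma 3 it is not in the leaf's code, so step 2 rejects.

Otherwise, some $i<s$ has $\|e\|_{A_i}\le\zeta_i$ and $\|e\|_{A_{i+1}}>\zeta_{i+1}$. Each repetition at level $i$ rejects with probability at least $\zeta_i\zeta_{i+1}$. So step 1 rejects with probability at least $1-\exp(-2)>2/3$.

**Intervals.** Order the coordinates so that every node is an interval. Given an interval of length $\ell$, perform the repetitions of step 1 once for each non-root node that meets it. Perform step 2 for each leaf that meets it. If all checks pass, output $w$ on the interval. Soundness follows by applying the argument above to any one error in the interval.

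At each depth, at most two nodes meet the interval without lying inside it. These nodes cost $\varepsilon^{-O(1)}\log n$ queries in total.

A non-root node $A$ inside the interval has a parent of size at most $|A|^2$. So for large $n$ its tests cost
$$(\varepsilon^{-1}\log\log n)^{O(1)}\log|A|\le|A|/(\log n)^{1/3}.$$
Summed over all such nodes at all $O(\log\log n)$ depths, this is $o(1)\cdot\ell$. Reading the leaves inside the interval costs at most $\ell$. ∎

## 7. Proof of Theorem 2

Notation in this section is independent of Sections 2–6. A *$p$-random subset* contains each element independently with probability $p$. A *$p$-sample* of a word $y$ is a $p$-random set $W\subseteq[n]$ together with $y|_W$.

We use Janson's lower-tail inequality [Jan]. Let $W$ be $p$-random, and let $Z=\sum_Fw_F\mathbf 1\{F\subseteq W\}$ with all $w_F\ge0$. Then for $t>0$,
$$\Pr[Z\le\mathbb EZ-t]\le\exp\Big(-\frac{t^2}{2\Delta}\Big),\qquad\Delta=\sum_{F\cap F'\ne\emptyset}w_Fw_{F'}\,p^{|F\cup F'|}.\tag{5}$$
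The sum is over ordered pairs and includes $F=F'$. This weighted form follows from the unweighted one by repeating sets, rescaling and taking limits.

Completeness implies $k\le n$ and $Q\ge1$. Repeat the decoder a constant number of times. Output a bit if a strict majority of the repetitions output it, and output $\bot$ otherwise. At the cost of a constant factor in $Q$, we may thus assume that:

* on $C(x)$, the decoder outputs $x_i$ with probability at least $0.99$;
* within distance $\delta n$ of $C(x)$, it outputs $1-x_i$ with probability at most $0.01$;
* it never repeats a query.

Put $\eta=10^{-4}$ and $p=k/(10n)$. Let $B$ be the least power of 2 that is at least $2/(\eta p)$, and let $L=\lfloor\log_B(\delta n)\rfloor$. Since $\log B=O(\log(2n/k))$, it suffices to prove $L<5Q/\eta$.

**Suppose instead that $L\ge5Q/\eta$.** We will recover each message bit from samples that are too small to allow this.

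Fix $i$ and $y=C(x)$. Let $S$ be the set of queries in a random run of the decoder, on input $y$ unless stated otherwise. For $u\in S$, let $S_{<u}$ be the set of queries made before $u$. Put $\pi_u=\Pr[u\in S]$. The numbers $B,B^2,\dots,B^L$ are called *scales*. Every scale is a power of 2 between $2\cdot10^5$ and $\delta n$.

### 7.1 Choosing a scale

The next lemma adapts the "good boundary" argument of [GGS1].

**Lemma 10.** There are a scale $M$ and a set of *good* runs, of probability at least $1-\eta$, with the following properties. Put $K=\{u:\pi_u>1/M\}$ and $P=S\setminus K$.

**(a)** $\sum_u\min(1,M\pi_u)^2\le\eta M$. In particular, $|K|\le\eta M$.

**(b)** For two independent runs, with corresponding sets $P$ and $P'$,
$$\mathbb E\Big[\mathbf 1\{\text{the first run is good and }P\cap P'\neq\emptyset\}\;p^{-|P\cap P'|}\Big]\le\eta/M .$$

*Proof.* Define the *level* of a coordinate $u$ with $\pi_u>0$ to be $\lfloor\log_B(1/\pi_u)\rfloor$. Call a run *$j$-good* if, for every integer $t\ge0$, at most $t$ of its queries have level in $[j,j+t]$.

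A run fails to be $j$-good for at most $Q$ values of $j\in[L]$. To see this, take the least failing $j$ and an interval $[j,j+t]$ that contains the levels of at least $t+1$ queries. Repeat with the least failing value beyond that interval. The resulting intervals are disjoint, cover all failing values, and contain at most $Q$ integers in total.

Summing two geometric series gives $\sum_jB^{-j}\min(1,B^j\pi_u)^2\le4\pi_u$. Also $\sum_u\pi_u\le Q$. Hence
$$\sum_{j=1}^L\Big(\Pr[\text{the run is not $j$-good}]+B^{-j}\sum_u\min(1,B^j\pi_u)^2\Big)\le5Q\le\eta L .$$
Choose a $j$ whose term is at most $\eta$. Put $M=B^j$, and let "good" mean $j$-good. This gives (a) and the bound on the probability of good runs.

For (b), fix a good first run. List $P$ as $u_1,u_2,\dots$ in nondecreasing order of level. All these levels are at least $j$, so goodness forces $u_t$ to have level at least $j+t$. Thus $\Pr[u_t\in P']\le B^{-t}/M$. If $u_t$ is the last element of the list that lies in $P'$, then $|P\cap P'|\le t$. So the expectation is at most $\sum_{t\ge1}(pB)^{-t}/M\le\eta/M$. ∎

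### 7.2 Learning the frequently queried coordinates

Because the decoder is adaptive, $K$ depends on the unknown word $y$. We cannot afford to enumerate all possibilities for it.

**Lemma 11.** For each scale $M$ there is a randomized procedure, not depending on $x$, with the following behaviour. It receives two independent $2p$-samples of $y$. It outputs a list of at most $2^M$ partial assignments, each on at most $M$ coordinates.

If $M$ is the scale of Lemma 10, then with probability at least $0.98$ the list contains $y|_H$ for some $H\subseteq K$ satisfying
$$\Pr[S\cap K\not\subseteq H]\le0.03.\tag{6}$$

*Proof.* Let $\alpha$ be a partial assignment with domain $H$, and let $y^\alpha$ be $y$ overwritten by $\alpha$. For $u\notin H$, define the score
$$s_u(\alpha,W)=\mathbb E\Big[\mathbf 1\{u\in S,\ S_{<u}\subseteq H\cup W\}\;p^{-|S_{<u}\setminus H|}\Big],$$
where the expectation is over a run on $y^\alpha$. These are inverse-probability weights, as in [GGS2]. The score can be computed from $\alpha$, $W$ and $y|_W$.

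**The procedure.** Given sets $W_1$ and $W_2$, call $u\notin H$ *eligible* if both $s_u(\alpha,W_1)$ and $s_u(\alpha,W_2)$ are at least $1/M$.

A *search* starts with the empty assignment. At each step it examines the least eligible coordinate not yet examined on the current branch. It then branches three ways: assign 0, assign 1, or skip. A branch stops after $M/4$ steps, or when no such coordinate exists. It outputs its final assignment.

The procedure makes $2^{M/4}$ trials. In each trial it flips a fresh fair "keep or discard" coin for each coordinate of $[n]$ and each of the two samples. It runs a search with the kept parts $W_1,W_2$ of the samples. The combined list has size at most $6^{M/4}\le2^M$.

**A trial that avoids $K$.** Let $M$ be the scale of Lemma 10. In one trial, all $2|K|$ coins at $K$ say "discard" with probability at least $2^{-2\eta M}$. So this happens in some trial, except with probability less than $0.001$. In the first such trial, $W_1$ and $W_2$ are independent $p$-random subsets of $[n]\setminus K$.

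In that trial, follow the branch that assigns $y_u$ when $u\in K$ and skips $u$ otherwise. Along it, $\alpha=y|_H$ with $H\subseteq K$, so $y^\alpha=y$.

**The branch is short.** If $H\subseteq K$ and $W\cap K=\emptyset$, then
$$s_u(y|_H,W)\le s_u^*(W):=\mathbb E\Big[\mathbf 1\{u\in S,\ S_{<u}\setminus K\subseteq W\}\;p^{-|S_{<u}\setminus K|}\Big].$$
Indeed, $S_{<u}\subseteq H\cup W$ implies $S_{<u}\setminus H=S_{<u}\setminus K$.

The quantity $s_u^*(W)$ does not depend on $H$, and its mean over $W$ is $\pi_u$. By Markov's inequality and independence, $s_u^*(W_1)$ and $s_u^*(W_2)$ are both at least $1/M$ with probability at most $\min(1,M\pi_u)^2$. By Lemma 10(a), fewer than $M/4$ coordinates have this property, except with probability $4\eta$.

In that case the branch stops because no unexamined coordinate is eligible. Every examined element of $K$ was assigned. So for the final $H$, no element of $K\setminus H$ is eligible.

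**The branch finds enough of $K$.** Fix any disjoint sets $H,A\subseteq K$. Let $\mathcal E(H,A)$ be the event that a run on $y$ is good, that it queries $K\setminus H$, and that its first such query $u$ lies in $A$. On this event $S_{<u}\setminus H=S_{<u}\setminus K$. Therefore
$$\sum_{u\in A}s_u(y|_H,W)\ \ge\ Z(W):=\mathbb E\Big[\mathbf 1_{\mathcal E(H,A)}\,\mathbf 1\{S_{<u}\setminus K\subseteq W\}\;p^{-|S_{<u}\setminus K|}\Big].$$

For a $p$-random $W\subseteq[n]\setminus K$, the variable $Z$ has the form required in (5), and its mean is $\Pr[\mathcal E(H,A)]$. Since $S_{<u}\setminus K\subseteq P$, Lemma 10(b) gives $\Delta\le\eta/M$. Taking $t=0.01$ in (5), we obtain
$$\Pr[\mathcal E(H,A)]\le\sum_{u\in A}s_u(y|_H,W)+0.01,\tag{7}$$
except with probability $\exp(-M/2)$. By a union bound, (7) holds for both $W_1,W_2$ and all pairs $H,A$, except with probability $2\cdot3^{|K|}\exp(-M/2)<0.001$.

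Now let $H$ be the final domain of the branch. Partition $K\setminus H$ into $A_1$ and $A_2$ so that $s_u(y|_H,W_a)<1/M$ for all $u\in A_a$. By (7),
$$\Pr[S\cap K\not\subseteq H]\le\eta+\Pr[\mathcal E(H,A_1)]+\Pr[\mathcal E(H,A_2)]\le\eta+|K|/M+0.02\le0.03 .$$
The three failure probabilities sum to less than $0.02$. ∎

### 7.3 Verifying a guess

We count disjoint simulated runs, as in the disjointness lemma of Erdős and Tetali [ET]. This plays the role of the capped estimator in [GGS2].

**Lemma 12.** There is a randomized verifier, not depending on $x$, with the following behaviour. It receives a scale $M$, a partial assignment $\alpha$ on at most $M$ coordinates, a bit $b$, and an independent $p$-sample $(W,y|_W)$.

**(a)** If $b\ne x_i$, it accepts with probability at most $4^{-M}$.

**(b)** Suppose that $b=x_i$, that $M$ is the scale of Lemma 10, and that $\alpha=y|_H$ with $H\subseteq K$ satisfying (6). Then it accepts with probability at least $0.99$.

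*Proof.* Let $H$ be the domain of $\alpha$, and fix an integer $\Lambda\ge Mp^{-Q}$. Consider $\Lambda$ independent runs on $y^\alpha$, each with an independent uniform number $z\in[0,1]$. The *petal* of a run is $S\setminus H$. A run is *selected* if its petal lies in $W$, it outputs $b$, and
$$z\le Mp^{-|S\setminus H|}/\Lambda .$$
The verifier can find the selected runs, by abandoning any run that queries outside $H\cup W$. It accepts if some $M/2$ selected runs have pairwise disjoint petals.

Condition on the coins of all runs. A run that outputs $b$ is then selected with probability exactly $M/\Lambda$. Runs with pairwise disjoint petals are selected independently.

(a) Since $|H|\le\delta n$, each run outputs $b$ with probability at most $0.01$. So the acceptance probability is at most
$$\binom{\Lambda}{M/2}\Big(\frac{0.01M}{\Lambda}\Big)^{M/2}\le0.06^{M/2}\le4^{-M}.$$

(b) Here $y^\alpha=y$. Call a run *typical* if it is good, outputs $x_i$, and has $S\cap K\subseteq H$. A run is typical with probability at least $0.95$, and its petal is then $P=S\setminus K$.

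Let $Y$ be the number of selected typical runs, so that $0.95M\le\mathbb EY\le M$. Let $Y'$ be the number of ordered pairs of distinct selected typical runs whose petals intersect.

Given their coins, two typical runs are both selected with probability $(M/\Lambda)^2p^{-|P\cap P'|}$. So Lemma 10(b) gives $\mathbb EY'\le\eta M$. Pairs of distinct runs with disjoint petals contribute at most $(\mathbb EY)^2$ to $\mathbb EY^2$. Hence
$$\mathrm{Var}\,Y\le\mathbb EY+\mathbb EY'\le2M .$$

By the inequalities of Chebyshev and Markov, $Y\ge3M/4$ and $Y'\le M/4$, except with probability $50/M+4\eta<0.01$. Discard each selected typical run whose petal meets that of another. At least $Y-Y'\ge M/2$ runs remain, and their petals are pairwise disjoint. ∎

### 7.4 The contradiction

Take two $2p$-samples and one $p$-sample of $C(x)$, all independent. To recover $x_i$, use the first two samples to build the list of Lemma 11 at every scale. Use the third sample to run the verifier on each listed assignment, at its scale, with both values of $b$. If exactly one bit is ever accepted, output it. Otherwise output 0.

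The wrong bit is accepted with probability at most $\sum_M2^M4^{-M}<0.01$. The right bit is accepted with probability at least $0.97$. So for every $x$ and $i$, the error probability is less than $0.1$.

Now let $x$ be uniform. The same three samples serve every $i$. By Fano's inequality and subadditivity of entropy, their mutual information with $x$ is at least $k(1-h_2(0.1))>k/2$.

On the other hand, the sampled positions are independent of $x$, and the expected number of revealed bits is at most $5pn=k/2$. So the mutual information is at most $k/2$. This contradiction proves Theorem 2. ∎

## References

* **[BGHSV]** E. Ben-Sasson, O. Goldreich, P. Harsha, M. Sudan, S. Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. *SIAM J. Comput.*, 2006.
* **[BZ]** J. Blocki, J. Zhang. Amortized relaxed locally decodable codes. arXiv:2609.16332.
* **[CY22]** G. Cohen, T. Yankovitz. Relaxed locally decodable and correctable codes: beyond tensoring. FOCS 2022.
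* **[CY24]** G. Cohen, T. Yankovitz. Asymptotically-good RLCCs with $(\log n)^{2+o(1)}$ queries. CCC 2024.
* **[DGL]** M. Dall'Agnol, T. Gur, O. Lachish. A structural theorem for local algorithms with applications to coding, testing, and verification. *SIAM J. Comput.*, 2023.
* **[ET]** P. Erdős, P. Tetali. Representations of integers as the sum of $k$ terms. *Random Structures & Algorithms*, 1990.
* **[GGS1]** G. Goldberg, T. Gur, S. Saraogi. Nearly tight lower bounds for relaxed locally decodable codes via robust daisies. arXiv:2511.21659.
* **[GGS2]** G. Goldberg, T. Gur, S. Saraogi. Lower bounds for adaptive relaxed locally decodable codes via the capped Horvitz–Thompson estimator. arXiv:2611.04678.
* **[GL]** T. Gur, O. Lachish. On the power of relaxed local decoding algorithms. *SIAM J. Comput.*, 2021.
* **[GRR]** T. Gur, G. Ramnarayan, R. Rothblum. Relaxed locally correctable codes. *Theory of Computing*, 2020.
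* **[HLW]** S. Hoory, N. Linial, A. Wigderson. Expander graphs and their applications. *Bull. AMS*, 2006.
* **[Jan]** S. Janson. Poisson approximation for large deviations. *Random Structures & Algorithms*, 1990.
* **[KM]** V. M. Kumar, G. Mon. Relaxed local correctability from local testing. STOC 2024.
* **[KT]** J. Katz, L. Trevisan. On the efficiency of local decoding procedures for error-correcting codes. STOC 2000.
* **[Pey]** R. Peyre. Tensorizing maximal correlations. arXiv:1004.1602.
* **[SS]** M. Sipser, D. Spielman. Expander codes. *IEEE Trans. Inform. Theory*, 1996.
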